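# Alternants and powers of the big diagonal: Haiman's theorems fail in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haiman proved that the ideal of the big diagonal in $(\mathbb C^2)^n$ is generated by alternating polynomials, and that its powers equal its symbolic powers. He conjectured the same for $(\mathbb C^d)^n$. We disprove both statements for every $d\ge3$. The first holds exactly when $d\le2$ or $n\le5$. The second fails even up to integral closure. To prove this we apply Lederer's slicing of point configurations to tangent vectors, and obtain divisors in the smoothable component of $\mathrm{Hilb}^n(\mathbb C^3)$ consisting of schemes supported at one point.

## 1. The problem and the results

Let $R=\mathbb C[p_1,\dots,p_n]$ be the coordinate ring of $(\mathbb C^d)^n$, and let $I_{ij}$ be the ideal of $\{p_i=p_j\}$. Put
$$I=\bigcap_{i<j}I_{ij},\qquad I^{(m)}=\bigcap_{i<j}I_{ij}^m .$$
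Let $J\subset I$ be the ideal generated by the polynomials that alternate under permutations of the points. These polynomials are spanned by the *alternants* $\det(\mu_i(p_j))$, where $\mu_1,\dots,\mu_n$ are distinct monomials in $d$ variables. A bar over an ideal denotes integral closure.

**Previous results.** For $d=1$, both $I$ and $J$ are generated by the Vandermonde determinant. For $d=2$, Haiman [H1] proved in his work on the $n!$ conjecture that
$$J=I\qquad\text{and}\qquad I^m=I^{(m)}\ \text{ for all } m. \tag{H}$$
He conjectured that the underlying freeness theorem, and with it (H), holds for all $d$; see [H1, §5.2] and [H2, Lecture 1].

For general $d$, it is elementary that $\sqrt J=I$. Ekedahl and Skjelnes [ES] showed that blowing up the products of two alternants on the symmetric product gives the smoothable component of the Hilbert scheme. Lee [Lee] showed that this component is not Cohen–Macaulay for nine points in $\mathbb C^8$. To my knowledge, neither assertion of (H) had been decided for any $d\ge3$. The literature is cited from memory.

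**New results.**

**Theorem 1.** There are $n_0,m_0$ such that $I^{(m)}\not\subset\overline{I^m}$ for all $d\ge3$, $n\ge n_0$ and $m\ge m_0$. In particular, $I^m\ne I^{(m)}$.

**Theorem 2.** We have $J=I$ if and only if $d\le2$ or $n\le5$. For all $n$ and $d$, we have $\overline J=I$.

The case $d\le 2$ of Theorem 2 is Haiman's. Theorem 1 comes from the following geometric phenomenon.

**Theorem 3.** There is a constant $c$ with the following property. If $k\ge1$ and
$$\binom{k+3}{3}-\frac{k^2}{6}+ck\ \le\ n\ \le\ \binom{k+3}{3}-ck, \tag{1}$$
then the smoothable component of $\mathrm{Hilb}^n(\mathbb C^3)$ contains a divisor consisting of schemes supported at a single point. For every sufficiently large $n$, the locus of nonreduced schemes in the smoothable component is reducible.

The integers $n$ satisfying (1) for some $k$ have density $1/3$. I do not optimize $c,n_0,m_0$.

**Method.** Lederer [Led] computes the dimension of the space of configurations with a given lexicographic initial ideal. He cuts a configuration into parallel slices and reassembles it by interpolation, so that the standard sets of the slices add by "Connect Four" addition.

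We use this idea to study configurations with a given ideal of *top-degree forms*. We take a stack of slices with about $k^3/6$ points, and slice each component of a tangent vector in its own coordinate direction. The tangent equations become triangular and leave only $O(k)$ parameters (§3). A stabilization argument reduces $O(k)$ to exactly $4$ for general configurations (§4). Theorems 1 and 3 follow (§5). The classification in Theorem 2 has a separate proof (§6).

The tangent problem is related to negative-weight deformations of cones over points, studied by Pinkham, Greuel and Stevens. I recall computer verifications by Stevens [St] of the corresponding vanishing for finitely many $n$ in $\mathbb P^3$. They are not used here.

## 2. Two preliminary facts

We add subscripts $n$, or $n,d$, when needed.

**Lemma 4.** $\overline J=I$.

*Proof.* Since $I$ is radical, $\overline J\subset I$. By the valuative criterion for integral closure, it suffices to show that $I_nO=J_nO$ whenever $O\supset\mathbb C$ is a discrete valuation ring and we evaluate at distinct points $p_1,\dots,p_n\in O^d$. We use induction on $n$, the case $n=1$ being trivial.

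The image $L_n$ of the evaluation map $O[x_1,\dots,x_d]\to O^n$ is a lattice, and its determinant generates $J_nO$. The projection $L_n\to L_{n-1}$ is onto, with kernel
$$\mathfrak c=\{g(p_n): g\in O[x_1,\dots,x_d],\ g(p_1)=\dots=g(p_{n-1})=0\}.$$
Hence $J_nO=\pi\mathfrak c$, where $\pi$ generates $J_{n-1}O$.

Let $f\in I_n$. Its coefficients as a polynomial in the last point lie in $I_{n-1}$. By induction, $f(p_1,\dots,p_{n-1},x)/\pi$ has coefficients in $O$. It vanishes at $p_1,\dots,p_{n-1}$, so $f(p_1,\dots,p_n)\in\pi\mathfrak c$. ∎

Let $\alpha$ be the least degree of a nonzero alternant, and let $\mathfrak m\subset R$ be the ideal of the origin. Powers of $\mathfrak m$ are integrally closed. Lemma 4 therefore gives $I\subset\mathfrak m^\alpha$ and
$$\overline{I^m}\subset\mathfrak m^{m\alpha}. \tag{2}$$

**Lemma 5.** Let $n'\ge n$ and $d\ge3$.

(a) If $I_{n,3}\neq J_{n,3}$, then $I_{n',d}\ne J_{n',d}$.

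(b) If $I_{n,3}^{(m)}$ contains a nonzero form of degree less than $m\alpha_{n,3}$, then $I_{n',d}^{(m)}\not\subset\overline{I_{n',d}^m}$.

*Proof.* Let $f$ be a homogeneous witness to the hypothesis, with $m=1$ in (a). Write $x_i$ for the first coordinate of $p_i$. Then
$$F=f\prod_{i<j,\ n<j\le n'}(x_j-x_i)^m\in I_{n',d}^{(m)}.$$
Define $\rho:R_{n',d}\to R_{n,3}$ by setting all coordinates after the third to zero and putting $p_j=(j,0,\dots,0)$ for $j>n$. It maps $I$ into $I$ and $J$ into $J$.

The lowest homogeneous part of $\rho(F)$ is a nonzero scalar multiple of $f$. This proves (a), because $J_{n,3}$ is homogeneous. It proves (b) by (2). ∎

## 3. The slicing estimate

In §§3–5 we take $d=3$. All constants in $O(\cdot)$ in §§3–4 are absolute.

Let $P\subset Q\subset\mathbb C[x,y,z]$ be the spaces of polynomials of degree at most $k-1$ and at most $k$. Put
$$N=\dim P=\binom{k+2}3,\qquad M=\dim Q=\binom{k+3}3.$$
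For a finite set $Z\subset\mathbb C^3$, let $W(Z)=\{f\in Q:f|_Z=0\}$. Call a pair $Z\subset Z'$ *admissible* if $P\to\mathbb C^Z$ is injective and $Q\to\mathbb C^{Z'}$ is surjective.

A *vector field on $Z$* is a map $\xi=(\xi^1,\xi^2,\xi^3):Z\to\mathbb C^3$. For a polynomial $f$, it gives the function $\xi f=\xi^1\partial_xf+\xi^2\partial_yf+\xi^3\partial_zf$ on $Z$. Define
$$K(Z,Z')=\{\xi:\ \xi f\in P|_Z\ \text{ for all } f\in W(Z')\}.$$
We shall see that $K(Z,Z)$ consists of the first-order motions of $Z$ that preserve its top-degree forms.

**Proposition 6.** For every $k\geq 1$ there is an admissible pair $Z\subset Z'$ with
$$k+1\le M-|Z'|=O(k),\qquad |Z'\setminus Z|=k^2/6+O(k),\qquad \dim K(Z,Z')=O(k).$$

*Proof.* **The configuration.** Let $\Theta=\{u\in\mathbb N^3:|u|=k\}$, where $|u|$ is the sum of the coordinates. Let $B\subset\Theta$ consist of $(k,0,0)$, the points
$$(k-r,\ s,\ r-s),\qquad 1\le r\le k,\quad s\in\{\lfloor r/3\rfloor,\ \lfloor r/3\rfloor+1,\ \lfloor r/2\rfloor,\ \lfloor r/2\rfloor+1\}, \tag{3}$$
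and all their cyclic permutations. Then $k+1\le|B|=O(k)$. Any one coordinate of a point in (3) determines $r$ up to $O(1)$ choices. Hence each plane $u_i=\text{const}$ contains $O(1)$ points of $B$.

Put
$$G=\{u\in\Theta\setminus B: u_2\equiv u_3 \bmod 3\},\qquad E=\Theta\setminus(B\cup G).$$
Then $|G|=k^2/6+O(k)$, and no two points of $G$ differ by a vector $e_i-e_j$ with $i\neq j$. Define subsets of $\mathbb N^3\subset\mathbb C^3$ by
$$Z=\{u:|u|<k\}\cup E,\qquad Z'=Z\cup G.$$
Both are *standard sets*, meaning that they are closed under decreasing coordinates.

For $u\in\mathbb N^3$, let $f_u=\binom x{u_1}\binom y{u_2}\binom z{u_3}$. We have $f_u(u)=1$, and $f_u(v)=0$ for $v\in\mathbb N^3$ unless $v\ge u$ coordinatewise. By triangularity, the monomials with exponents in a finite standard set form a basis of the functions on that set. The same holds in two variables. It follows that $Z\subset Z'$ is admissible. Also $f_\beta\in W(Z')$ for $\beta\in B$.

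Let $\nabla$ denote forward difference. For $\eta\in E$, the functional
$$\lambda_\eta(\varphi)=(\nabla_x^{\eta_1}\nabla_y^{\eta_2}\nabla_z^{\eta_3}\varphi)(0)$$
uses only values on the box $[0,\eta]\subset Z$, and it kills $P$. So every $\xi\in K(Z,Z')$ satisfies
$$\lambda_\eta(\xi f_\beta)=0\qquad(\eta\in E,\ \beta\in B). \tag{4}$$

**Slicing.** The slices $Z_i=\{(j,l):(i,j,l)\in Z\}$ are standard sets, with Connect Four sum $Z$. Interpolating slice by slice, as in [Led], write uniquely
$$\xi^1=\sum_{(i,j,l)\in Z}c_{ijl}\,\chi_i(x)\,y^jz^l,$$
where $\chi_i$ is $1$ on the slice $x=i$ and $0$ on the others. If $\xi^1\ne0$, define its *leading index* by taking first the least $i$ that occurs, and then the lexicographically greatest $(j,l)$ that occurs with this $i$.

Call $(i,j,l)\in Z$ *good* if $(j,l)\ne(0,0)$ and there are $s,t\ge0$ with
$$\beta=(i+j+l,\ s,\ t)\in B,\qquad \eta=(i,\ s+j,\ t+l)\in E.$$
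Otherwise call it *bad*. We claim that for $\xi\in K(Z,Z')$ the leading index of $\xi^1$ cannot be good.

Suppose it is. On the box $[0,\eta]$ we have $x\le i<\beta_1$. Thus $\binom x{\beta_1}$ vanishes there, and so do $\partial_yf_\beta$ and $\partial_zf_\beta$. Only $\xi^1$ contributes to (4), and only through the slice $x=i$.

Let $g(y,z)=\sum_{j',l'}c_{ij'l'}y^{j'}z^{l'}$, and let $\gamma\ne0$ be the derivative of $\binom x{\beta_1}$ at its simple root $i$. The identity $\binom{s+j}{v}\binom vs=\binom{s+j}s\binom j{v-s}$ gives
$$\lambda_\eta(\xi f_\beta)=\gamma\binom{s+j}s\binom{t+l}t(\nabla_y^j\nabla_z^lg)(s,t).$$
Since $y^jz^l$ is the leading monomial of $g$, the last factor equals $j!\,l!\,c_{ijl}\ne0$. This contradicts (4) and proves the claim.

The dimension of a space of functions equals the number of its leading indices. So the first components of elements of $K(Z,Z')$ form a space of dimension at most the number of bad indices.

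**Counting bad indices.** At most $k+1$ indices have $(j,l)=(0,0)$. Consider any other bad index, and put $r=k-i-j-l$. If $r=0$, then $(i,j,l)\in E$, and $s=t=0$ would make it good. Hence $r\ge1$.

For each value of $s$ in (3), the point $\eta(s)=(i,\ s+j,\ r-s+l)$ lies in $B\cup G$. Two consecutive values of $s$ cannot both give points of $G$. So $\eta(s),\eta(s')\in B$ for some
$$s\in\{\lfloor r/3\rfloor,\lfloor r/3\rfloor+1\},\qquad s'\in\{\lfloor r/2\rfloor,\lfloor r/2\rfloor+1\}.$$
There are $O(k)$ ordered pairs of points of $B$, possibly equal, with the same first coordinate. The pair $(\eta(s),\eta(s'))$ determines $s'-s=r/6+O(1)$. It therefore determines $r$, $s$ and $(i,j,l)$ up to $O(1)$ choices. So there are $O(k)$ bad indices.

The properties of $B$ and $G$ used here are invariant under cyclic permutation of the coordinates. The same bound therefore holds for $\xi^2$ and $\xi^3$. ∎

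## 4. From $O(k)$ to four

The space $K(Z,Z)$ always contains the constant vector fields. It also contains the dilation field $\xi(p)=p$, because $(x\partial_x+y\partial_y+z\partial_z-k)Q\subset P$.

**Proposition 7.** There is a constant $c$ such that, if (1) holds, a general set $Z$ of $n$ points has $\dim K(Z,Z)=4$.

We first prove a lemma. Homogenize, identifying $Q$ and $P$ with the forms of degree $k$ and $k-1$ in $X_0,\dots,X_3$. The four partial derivatives define a map of bundles on $\mathbb P^3$,
$$\mathrm{Jac}_Z:\mathcal O^4\to W(Z)^*\otimes\mathcal O(k-1).$$

**Lemma 8.** Let $k\ge3$ and $a\le M-8$. For a general set $Z$ of $a$ points, $\mathrm{Jac}_Z$ has rank $4$ outside a set of codimension at least two.

*Proof.* The $a$-tuples imposing independent conditions on $Q$ form an irreducible variety, over which the spaces $W(Z)$ form a vector bundle. Since $\mathbb P^3$ is proper, the dimension of the degeneracy locus is upper semicontinuous. One example therefore suffices.

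Let $\Gamma=\{F=F'=0\}$ be a general complete intersection of two surfaces of degree $k-1$. Its ideal has dimension $8$ in degree $k$. So its affine part contains a set $Z$ of $a$ points imposing independent conditions on $Q$.

The space $W(Z)$ contains all $X_iF$ and $X_iF'$. The Jacobian determinant of $X_0F,\dots,X_3F$ is $kF^4$, and similarly for $F'$. Hence the rank is $4$ off $\Gamma$. ∎

*Proof of Proposition 7.* We may assume $k$ is large, since increasing $c$ makes (1) empty for small $k$.

Choose general points $p_1,\dots,p_M$, so that each of the finitely many open conditions below holds for every ordering of them. Put $Z_a=\{p_1,\dots,p_a\}$. For $N\le a\le b\le M$, put $\kappa(a,b)=\dim K(Z_a,Z_b)$.

Over the space of admissible pairs, $K$ is the kernel of a map of vector bundles. Its dimension is thus smallest at a general pair. If $a_0,b_0$ are the sizes of the two sets in Proposition 6, we get
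$$\kappa(a_0,b_0)\le c_0k$$
for an absolute constant $c_0$.

**Step 1: monotonicity.** The differentials of the elements of $W(Z_{b_0})$ span the cotangent space at each point of $Z_{b_0}$. Otherwise, by symmetry, this would fail at every point. Then $K(Z_{a_0},Z_{b_0})$ would contain a nonzero field supported at any given point of $Z_{a_0}$. This would give $\kappa(a_0,b_0)\ge N>c_0k$.

The same spanning property follows for $Z_b$ whenever $b\le b_0$. For $a_0\le a<b\le b_0$, we obtain injections
$$K(Z_a,Z_{b-1})\subset K(Z_a,Z_b),\qquad K(Z_{a+1},Z_b)\hookrightarrow K(Z_a,Z_b), \tag{5}$$
the second given by restriction. To see that it is injective, suppose $\xi$ vanishes on $Z_a$. For $f\in W(Z_b)$, the polynomial in $P$ representing $\xi f$ vanishes on $Z_a$, so it is zero. Thus $\xi(p_{a+1})$ kills every $df$, and is zero.

**Step 2: stabilization.** By (5), the sequence $\kappa(a_0+j,b_0-j)$ is nonincreasing. It starts at or below $c_0k$ and has $k^2/12+O(k)$ terms. So there is $j\le c_0k$ such that $a=a_0+j$ and $b=b_0-j$ satisfy $a+1\le b-1$ and $\kappa(a,b)=\kappa(a+1,b-1)$. By (5) again,
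$$\kappa(a,b)=\kappa(a,b-1)=\kappa(a+1,b)=\kappa(a+1,b-1). \tag{6}$$

Let $a'\in\{a,a+1\}$. By (6) and symmetry,
$$K(Z_{a'},Z_b)=K(Z_{a'},Z_b\setminus\{p_i\})\qquad(a'<i\le b).$$
The spaces $W(Z_b\setminus\{p_i\})$ for these $i$ span $W(Z_{a'})$, because $Q\to\mathbb C^{Z_b}$ is onto. Therefore
$$K(Z_{a'},Z_b)=K(Z_{a'},Z_{a'}). \tag{7}$$
By (5)–(7), every element of $K(Z_a,Z_a)$ extends to an element of $K(Z_{a+1},Z_{a+1})$. With $Z_a$ fixed and general, this holds for all $p=p_{a+1}$ in a dense open subset of $\mathbb C^3$.

**Step 3: fields that extend are trivial.** Let $\xi\in K(Z_a,Z_a)$. Define the linear map $\theta:W(Z_a)\to P$ by $\theta(f)|_{Z_a}=\xi f$.

For general $p$, Step 2 provides a tangent vector $v$ at $p$ such that $\theta(f)(p)=v(f)$ whenever $f\in W(Z_a)$ and $f(p)=0$. Hence the functional $f\mapsto\theta(f)(p)$ on $W(Z_a)$ is a linear combination of the value and the first derivatives at $p$.

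View $\theta$ as a section of $W(Z_a)^*\otimes\mathcal O(k-1)$. By Euler's formula, it lies generically in the image of $\mathrm{Jac}_{Z_a}$. On the open set where this map has rank $4$, its image is a subbundle. There we can write
$$\theta=\sum_{i=0}^3r_i\,\partial/\partial X_i$$
with regular functions $r_i$. Lemma 8 applies, since $a\le b_0\le M-k-1$. So the $r_i$ extend to $\mathbb P^3$ and are constant.

Dehomogenizing, we see that $\xi$ acts on $W(Z_a)$ in the same way as the field $p\mapsto(r_1,r_2,r_3)-r_0p$ on $Z_a$. By the spanning property in Step 1, the two fields are equal. Thus $\kappa(a,a)=4$, and (7) gives $\kappa(a,b)=4$.

For $a\le n\le b$, (5) now gives $4\le\kappa(n,n)\le\kappa(a,b)=4$. Finally, $a=M-k^2/6+O(k)$ and $b=M-O(k)$. ∎

## 5. Proofs of Theorems 3 and 1

Let $n$ satisfy (1). Let $U\subset(\mathbb C^3)^n$ be the open set of tuples $Z$ of distinct points for which $(Z,Z)$ is admissible. Taking forms of degree $k$ defines a morphism
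$$\Phi:U\to\mathrm{Gr}(M-n,\ Q/P),\qquad Z\mapsto(W(Z)+P)/P.$$
Under a first-order motion $p\mapsto p+\varepsilon\xi(p)$, an element $f\in W(Z)$ deforms to $f-\varepsilon g$, where $g\in Q$ and $g|_Z=\xi f$. Since $Q/(W(Z)+P)=\mathbb C^Z/P|_Z$, the kernel of $d\Phi$ at $Z$ is $K(Z,Z)$. Proposition 7 and generic smoothness give
$$\dim\Phi(U)=3n-4. \tag{8}$$

*Proof of Theorem 3.* For $Z\in U$, the flat limit of $tZ$ as $t\to0$ has ideal
$$(\Phi(Z))+(x,y,z)^{k+1}.$$
Indeed, the limit ideal contains the top-degree form of every polynomial vanishing on $Z$. It therefore contains the displayed ideal, and both have colength $n$.

These schemes are smoothable and supported at the origin, and they determine $\Phi(Z)$. By (8), their translates form an irreducible family of dimension $3n-1$. The smoothable component has dimension $3n$, so the closure of this family is the required divisor.

For $n'\ge n$, add $n'-n$ general points. This gives a divisor in the smoothable component of $\mathrm{Hilb}^{n'}(\mathbb C^3)$ whose members have at most $n'-n+1$ support points. It is a component of the nonreduced locus. It is not the whole locus, which contains schemes with $n'-1$ support points. ∎

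*Proof of Theorem 1.* Fix one pair $(k,n)$ satisfying (1). Let $V$ be the span of the alternants formed from all $N$ monomials of degree less than $k$ and any $n-N$ monomials of degree $k$. These are exactly the alternants of the least degree $\alpha$.

An infinitesimal translation preserves alternation and lowers degree, so it kills $V$. Hence $V$ lies in the ring $R^0$ of translation invariants, a polynomial ring in $3n-3$ variables.

Up to a common factor, these alternants are the maximal minors of $Q/P\to\mathbb C^Z/P|_Z$. They are therefore the Plücker coordinates of $\Phi$. Let $V^m\subset R^0_{m\alpha}$ be the span of the products of $m$ elements of $V$. Then $\bigoplus_mV^m$ is the homogeneous coordinate ring of the closure of $\Phi(U)$. By (8), $\dim V^m$ is eventually a polynomial in $m$ of degree $3n-4$.

Let $\ell=x_1+x_2-2x_3\in R^0$, where $x_i$ is the first coordinate of $p_i$. The part of $R^0/(\ell)$ of degree $m\alpha$ has dimension a polynomial in $m$ of degree $3n-5$. So for every large $m$, some nonzero $F\in V^m$ is divisible by $\ell$.

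For all $i<j$, we have $F\in I_{ij}^m$ and $\ell\notin I_{ij}$, and $I_{ij}^m$ is $I_{ij}$-primary. Thus $F/\ell\in I^{(m)}$. Its degree is $m\alpha-1$, so Lemma 5(b) finishes the proof. ∎

## 6. Proof of Theorem 2

By Lemma 4 and Haiman's theorem, two cases remain.

### 6.1. Failure for $d\ge3$ and $n\ge6$

By Lemma 5(a), we may take $d=3$ and $n=6$. Write $[ijkl]$ for the determinant of the functions $1,x,y,z$ at $p_i,p_j,p_k,p_l$, and put
$$f=[1234]\,[1256]\,[3456].$$
This is a nonzero form of degree $9$. Every pair of indices occurs in some bracket, so $f\in I$. Each of the transpositions $(12),(34),(56)$ changes the sign of exactly two brackets, so it fixes $f$.

Every nonzero alternant has degree at least $0+1+1+1+2+2=7$. Thus the degree $9$ part of $J$ is spanned by products $\mu\Delta$, with $\Delta$ an alternant and $\mu$ a monomial of degree at most $2$. Such a monomial involves at most two points. So one of the three transpositions fixes $\mu$ and negates $\mu\Delta$.

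Averaging over $\langle(12),(34),(56)\rangle$ therefore kills the degree $9$ part of $J$ and fixes $f$. Hence $f\notin J$.

### 6.2. Equality for $n\le5$

Let $A=\mathbb C[x_1,\dots,x_d]$, with graded pieces $A_q$. Consider the Koszul complex of all quadrics,
$$\partial:\Lambda^jA_2\otimes A_q\to\Lambda^{j-1}A_2\otimes A_{q+2}.$$
Write $\mathsf Z_{j,q}$, $\mathsf B_{j,q}$ and $\mathsf H_{j,q}$ for its cycles, boundaries and homology at $\Lambda^jA_2\otimes A_q$.

We use a theorem of Józefiak, Pragacz and Weyman ([JPW]; see also [RR]): *$\mathsf H_{j,q}$ is the direct sum of the Schur modules $S_\lambda(A_1)$ over the self-conjugate partitions $\lambda$ of $2j+q$ with exactly $q$ diagonal boxes.* Such a partition has $2j+q\ge q^2$. Hence
$$\mathsf H_{j,q}=0\qquad\text{for } j\le2,\ q\ge3. \tag{9}$$

**Proposition 9.** Let $n=h+3$ with $0\le h\le2$. If $f\in I$ alternates in the last $h$ points, then $f\in J$.

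*Proof.* Put $T=\mathbb C[p_1,p_2,p_3]$. Using determinants, identify $T\otimes\Lambda^jA$ with the polynomials in $p_1,p_2,p_3$ and $j$ further points that alternate in the further points. Substituting $p_i$ for the first further point is the contraction $\iota_i$ with the functional $a\mapsto a(p_i)$. Define the $T$-module
$$H=\frac{\{\omega\in T\otimes\Lambda^hA:\ \iota_1\omega=\iota_2\omega=\iota_3\omega=0\}}{\iota_1\iota_2\iota_3(T\otimes\Lambda^{h+3}A)}.$$
The denominator consists of $T$-linear combinations of alternants in all $n$ points, so it lies in $J$. The numerator contains $f$. It suffices to prove $[f]=0$ in $H$.

Let $\Sigma=\{p_1=p_2=p_3\}$. We show that $[f]$ is supported on $\Sigma$, and then that no nonzero element of $H$ is supported on $\Sigma$.

**Step 1: $[f]$ vanishes off $\Sigma$.** Let $O$ be the local ring of $T$ at a point outside $\Sigma$. After renumbering, $p_3$ differs there from both $p_1$ and $p_2$. Choose $e_3\in F=O\otimes A$ with values $(0,0,1)$ at the three points, and put $e_1=1-e_3$. Then
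$$F=Oe_1\oplus Oe_3\oplus F',\qquad F'=\ker\iota_1\cap\ker\iota_3.$$
On $\Lambda F$, both the common kernel of $\iota_1,\iota_3$ and the image of $\iota_1\iota_3$ equal $\Lambda F'$. So $H\otimes O$ is the $h$-th homology of the Koszul complex $(\Lambda F',\iota_2)$. Moreover $\iota_2(F')=\mathfrak a$, where $\mathfrak a=I_{12}O$.

If $\mathfrak a=O$, this complex is exact. Otherwise, lift the regular sequence of $d$ generators of $\mathfrak a$ to $F'$. The lifts are independent modulo the maximal ideal, so they span a free direct summand. A complement $F''$ is projective, and can be adjusted so that $\iota_2F''=0$. The homology is then $\Lambda F''/\mathfrak a\Lambda F''$, which injects into $\Lambda F'/\mathfrak a\Lambda F'$. Since $f$ vanishes on $p_1=p_2$, its class is zero.

**Step 2: $H$ as hypercohomology.** Put $u=p_2-p_1$ and $v=p_3-p_1$. Use the monomials in $x-p_1$ as a $T$-basis of $T\otimes A$, and split off the monomial $1$ by means of $\iota_1$. The coordinates of $p_1$ are now free parameters, and we drop them. So we may take $T=\mathbb C[u,v]$ and
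$$H=\frac{\ker\iota_2\cap\ker\iota_3\ \text{ in }\ T\otimes\Lambda^hA_{\ge1}}{\iota_2\iota_3(T\otimes\Lambda^{h+2}A_{\ge1})},$$
where $\iota_2$ and $\iota_3$ are contraction with evaluation at $u$ and at $v$.

On $\mathbb P^1\times\operatorname{Spec}T$, with coordinates $(s:t)$ on $\mathbb P^1$, consider the Koszul complex
$$\mathcal K_j=\Lambda^jA_{\ge1}\otimes\mathcal O(h-j),\qquad\text{with differential } s\iota_2+t\iota_3.$$
Place $\mathcal K_j$ in cohomological degree $-j$. It has $H^0$ only for $j\le h$, and $H^1$ only for $j\ge h+2$.

In the hypercohomology spectral sequence, the kernel of the first differential on $H^0(\mathcal K_h)$ is $\ker\iota_2\cap\ker\iota_3$. The second differential sends the Čech class $\omega/(st)\in H^1(\mathcal K_{h+2})$ to $\pm\iota_2\iota_3\omega$. Hence
$$H\cong\mathbb H^{-h}(\mathcal K)$$
as $T$-modules.

**Step 3: simplifying $\mathcal K$.** The linear monomials give the regular sequence $su_i+tv_i$. Its zero scheme $Y$ is the total space of $\mathcal O_{\mathbb P^1}(-1)^d$, parametrized by $u=tw$, $v=-sw$. So $\mathcal K$ is quasi-isomorphic to the Koszul complex on $Y$ of the remaining monomials.

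On $Y$, a monomial $x^\gamma$ of degree $r$ gives the section
$$st\,\bigl(t^{r-1}-(-s)^{r-1}\bigr)w^\gamma.$$
For $r=2$ this is $\delta w^\gamma$, where $\delta=st(s+t)$. For $r\ge3$ it is a global function on $Y$ times one of the sections with $r=2$. After a change of basis, the generators of degree at least $3$ therefore have zero differential.

It follows that $H$ is a direct sum of copies of the modules $\mathbb H^{-g}(\mathcal C^g)$ for integers $g\le h$, where
$$\mathcal C^g_j=\Lambda^jA_2\otimes\mathcal O_Y(g-j),\qquad\text{with differential }\delta\partial.$$

**Step 4: no element is supported at $u=v=0$.** Push forward along the affine map $Y\to\mathbb P^1$. The homology sheaves of $\mathcal C^g$ become
$$\mathcal H_j=\bigoplus_{q\ge0}\frac{\mathsf Z_{j,q}\otimes\mathcal O(q+g-j)}{\delta\cdot\bigl(\mathsf B_{j,q}\otimes\mathcal O(q+g-j-3)\bigr)}.$$
The sheaf $\mathcal H_{g+1}$ is a quotient of a sum of line bundles of degree at least $-1$. So $H^1(\mathcal H_{g+1})=0$, and $\mathbb H^{-g}(\mathcal C^g)=H^0(\mathcal H_g)$.

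Reduction modulo $\delta$ gives a $T$-linear map $\mathcal H_g\to\mathcal C^g_g|_{\delta=0}$, with kernel
$$\bigoplus_q\mathsf H_{g,q}\otimes\mathcal O(q-3).$$
Since $g\le2$, (9) shows that this kernel has no nonzero global sections.

Thus $H^0(\mathcal H_g)$ embeds in the sections of a free sheaf on $\{\delta=0\}\subset Y$. This locus consists of three disjoint copies of $\mathbb C^d$, and on each the ideal $(u,v)$ defines the origin. No nonzero section is killed by a power of $(u,v)$. The same therefore holds in $H$, and Step 1 gives $[f]=0$. ∎

We can now finish the proof of Theorem 2. For $n\le2$, the equality $I=J$ is immediate. For $n=3,4$, the alternation hypothesis in Proposition 9 is empty, so $I=J$.

Let $n=5$. By Proposition 9, $f-(45)f\in J$ for every $f\in I$. By conjugation, every transposition acts trivially on $I/J$, and hence so does $S_5$.

Suppose $I\ne J$, and choose a homogeneous $f\in I\setminus J$ of least degree. After averaging, we may assume $f$ is symmetric. In the coordinates $p_i\pm p_j$, it is even in $p_i-p_j$ and vanishes when $p_i=p_j$. Hence $f\in I_{ij}^2$ for all $i<j$. All first partial derivatives of $f$ therefore lie in $I$, and by minimality they lie in $J$. Euler's formula gives $f\in J$, a contradiction. ∎
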